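\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cl}{\mathcal}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}

\title{Soliton Resolution for Systems of Extended Charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Abraham model of classical electrodynamics, in which $N$ rigid charge distributions in $\R^3$ move under the Lorentz force of the Maxwell field that they generate. For a Gaussian form factor, and for any form factor whose Fourier transform has no zeros and decays faster than every exponential, we prove soliton resolution for all finite energy solutions. The accelerations tend to zero, and the field converges in the energy norm to a sum of $N$ comoving Coulomb fields and a free wave. The number of particles, their masses and their charges are arbitrary, and no symmetry is assumed. For a general form factor satisfying the Wiener condition, we obtain the same conclusion for generic charges and for every bound system. Earlier results of this kind concern a single particle. The main new ingredient is that point charges which emit no radiation travel along algebraic curves.
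\end{abstract}

\maketitle

\section{Introduction}

An accelerated charge loses energy to the electromagnetic field. One expects this loss to damp all accelerations in an isolated system of classical charges. The standard setting in which this is a precise mathematical statement is the Abraham model, also called the Maxwell--Lorentz system (see the monograph \cite{spohn}). Fix masses $m_j>0$ and charges $e_j\in\R\setminus\{0\}$, $1\le j\le N$, and a real radial Schwartz function $\vphi$ on $\R^3$, the \emph{form factor}. Particles with positions $q_j$ and velocities $v_j$ carry the densities
\[
\rho=\sum_j e_j\vphi(x-q_j),\qquad J=\sum_j e_jv_j\vphi(x-q_j).
\]
With $F=E+iB$ and $f^\vphi=\vphi*f$, the equations are
\begin{align}\label{abr}
\begin{split}
&\p_tF=-i\nabla\times F-J,\qquad \nabla\cdot F=\rho,\\
&\dot q_j=v_j=\frac{p_j}{\sqrt{m_j^2+|p_j|^2}},\qquad
\dot p_j=e_j\big(E^\vphi+v_j\times B^\vphi\big)(t,q_j).
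\end{split}
\end{align}
The conserved energy is
\[
\cl E=\sum_j\sqrt{m_j^2+|p_j|^2}+\frac12\|F\|_{L^2}^2 .
\]
The energy space $\cl H$ consists of all $(F,q,p)\in L^2(\R^3;\C^3)\times\R^{3N}\times\R^{3N}$ with $\nabla\cdot F=\rho$. We write $S(t)=\exp(-it\nabla\times)$ for the unitary group of the free Maxwell equations.

For $|v|<1$, a unit charge moving with constant velocity $v$ is accompanied by the Coulomb field $Q_v(x-q(t))$, where
\begin{align}\label{sol}
Q_v=E_v+iB_v,\quad E_v=-\nabla\phi_v+(v\cdot\nabla\phi_v)v,\quad B_v=-v\times\nabla\phi_v,\quad
\hat\phi_v(k)=\frac{\hat\vphi(k)}{|k|^2-(v\cdot k)^2}.
\end{align}
These are the solitons of the model. The soliton resolution conjecture for \eqref{abr} predicts that every finite energy solution separates into such solitons and a free wave. Since some rigid distributions can oscillate without radiating \cite{schott}, one imposes the \emph{Wiener condition} of Komech, Spohn and Kunze \cite{ksk},
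\begin{align}\label{W}
\hat\vphi(k)\neq0\quad\text{for all }k\in\R^3.\tag{W}
\end{align}

Much is known for one particle. Under \eqref{W}, for compactly supported $\vphi$ and fields with suitable decay, Komech and Spohn \cite{ks} proved that the acceleration tends to zero. Imaikin, Komech and Mauser \cite{ikm} proved that the velocity converges and that the field tends to a soliton locally in space. Asymptotics in the full energy norm were obtained by Imaikin, Komech and Spohn for weak coupling \cite{iks1} and, under further conditions on $\vphi$, near a soliton \cite{iks2}. See \cite{kk} for a survey. For several particles, Kunze and Spohn \cite{kus} described slow, widely separated charges on long finite time intervals. To our knowledge, no large data relaxation theorem was known for any $N\ge2$.

The difficulty is interference. The energy bounds only the \emph{sum} of the waves emitted by the particles, and these waves can cancel. For example, two equal charges moving along a line according to
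\begin{align}\label{hyp}
x_\pm(t)=\pm\sqrt{1+b^2t^2},\qquad 0<b<1,
\end{align}
emit no radiation in any direction (see Section 6). Our main result is the following.

\begin{thm}\label{t1}
Assume \eqref{W} and
\begin{itemize}
\item[(A)] $e^{a|k|}\hat\vphi(k)$ is bounded for every $a>0$.
\end{itemize}
Then for any $N$, any masses and charges, and any data in $\cl H$, the solution of \eqref{abr} satisfies
\begin{align}\label{acc}
\lim_{t\to\infty}\dot v_j(t)=0,\qquad 1\le j\le N,
\end{align}
and there is a divergence free $F_+\in L^2$ such that
\begin{align}\label{res}
F(t)=\sum_je_jQ_{v_j(t)}(\cdot-q_j(t))+S(t)F_++o_{L^2}(1)\qquad\text{as }t\to\infty .
\end{align}
\end{thm}

Theorem \ref{t1} applies to Gaussian form factors. For other form factors, including compactly supported ones, we prove the following.

\begin{thm}\label{t2}
Assume \eqref{W}. Then \eqref{acc} and \eqref{res} hold for a solution with data in $\cl H$ in each of the following cases:
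\begin{itemize}
\item[(B)] no two disjoint sets of particles have the same nonzero total charge;
\item[(C)] $\sup_{t\ge0}|q_j(t)-q_k(t)|<\infty$ for all $j,k$.
\end{itemize}
\end{thm}

Condition (B) excludes only finitely many hyperplanes in the space of charges. It holds if $N=1$, and if $N=2$ and $e_1\ne e_2$. The corresponding statements as $t\to-\infty$ follow by time reversal. We record three consequences, writing $W_v=\vphi*\phi_v$. The last one is the radiative collapse of the classical atom.

\begin{cor}\label{c1}
Assume \eqref{W}, and consider a solution with data in $\cl H$.
\begin{itemize}
\item[(i)] If $N=1$, then $v_1(t)$ converges as $t\to\infty$.
\item[(ii)] If \textup{(C)} holds, then $v_j-v_1\to0$ and $\sum_ke_k\nabla W_{v_1}(q_j-q_k)\to0$ for every $j$. Thus a bound system approaches the set of rigidly travelling equilibria.
\item[(iii)] If $N=2$ and $\vphi$ is Gaussian, then either $|q_1-q_2|\to\infty$, or $q_1-q_2\to0$ and both velocities converge to the same limit. The second alternative holds whenever
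$\cl E<m_1+m_2+\frac12(e_1^2+e_2^2)\|Q_0\|_{L^2}^2$.
\end{itemize}
\end{cor}

Even for $N=1$, the expansion \eqref{res} for all finite energy data appears to be new. We leave two questions open. We do not prove that the velocities converge for general $N$. We also do not know whether Theorem \ref{t2} holds without (B) and (C).

Our road map is the proof by Rodriguez \cite{rod} of soliton resolution for wave maps on a wormhole. That proof builds on the compactness/rigidity method of Kenig and Merle \cite{km} and on the channels of energy of \cite{dkm,kls}; see \cite{jeong} for a recent result of the same type for the Skyrme model. Its key idea is that a failure of resolution produces a solution which sends no energy to infinity. The behavior of such a solution at spatial infinity is so constrained that it must be static, first far away and then everywhere.

We carry out this scheme in three steps. First, we extract the radiation and show that \eqref{acc} implies \eqref{res}. Second, if \eqref{acc} fails, we obtain by compactness a solution of \eqref{abr} which accelerates but does not radiate. Third, we prove that there is no such solution. In \cite{rod} the rigidity argument starts from the leading coefficients of the solution at infinity. Here we need all the multipole moments, and we show that they are polynomials in the retarded time. This forces the charges onto algebraic curves, of which \eqref{hyp} is an example. Under (B) or (C) these curves are lines. Under (A) we continue the Lorentz force law to the complex points of the curve and apply Liouville's theorem.

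The paper is organized as follows. Section 2 treats the Cauchy problem and the solitons. Section 3 recalls the translation representation of free Maxwell fields and proves an estimate for integrals over the sphere. Sections 4, 5 and 6 contain the three steps, and the theorems are deduced at the end of Section 6.

\section{The Cauchy Problem and Solitons}

We normalize the Fourier transform by $\hat f(k)=\int e^{-ik\cdot x}f\,dx$, write $\la x\ra=(1+|x|^2)^{1/2}$, and denote the field momentum by $\cl P(F)=\int E\times B\,dx$.

\begin{ppn}\label{cauchy}
For any data in $\cl H$, the system \eqref{abr} has a unique solution in $C(\R;\cl H)$. The energy $\cl E$ and the momentum $\sum_jp_j+\cl P(F)$ are conserved. Each $q_j$ is smooth, its derivatives of positive order are bounded, and $|v_j|\le\bar v$ for some $\bar v<1$.
\end{ppn}

\begin{proof}
This is well known \cite{ks,spohn}, and we recall why compact support of $\vphi$ is not needed. The field equation is understood as
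\begin{align}\label{duh}
F(t)=S(t-t_0)F(t_0)-\int_{t_0}^tS(t-s)J(s)\,ds .
\end{align}
The maps $(q,p)\mapsto J\in L^2$ and $(F,q)\mapsto F^\vphi(q_j)$ are Lipschitz where $F$ and $p$ are bounded, so a contraction argument gives a unique local solution. The constraint persists because $\p_t\rho+\nabla\cdot J=0$. The identities
\[
\frac d{dt}\frac12\|F\|^2_{L^2}=-\int J\cdot E\,dx,\qquad \frac d{dt}\cl P(F)=-\int(\rho E+J\times B)\,dx
\]
follow by mollifying in $x$, and they give the conservation laws. The energy bounds $F$ and $p$, which yields global existence and $\bar v<1$. All spatial derivatives of $F^\vphi$ are bounded by the Cauchy--Schwarz inequality. The remaining bounds follow by differentiating \eqref{abr}.
\end{proof}

From now on, implicit constants may depend on $\vphi$, the masses, the charges and the solution. We next collect the properties of the solitons.

\begin{lem}\label{sollem}
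The map $v\mapsto Q_v\in L^2$ is continuous on $\{|v|<1\}$, and $\nabla\cdot Q_v=\vphi$. For $|v|,|v'|<1$,
\begin{align}\label{force}
E_{v'}^\vphi+v\times B_{v'}^\vphi=-\Lambda(v,v')\nabla W_{v'},\qquad
\Lambda(v,v')n:=(1-v\cdot v')n-((v'-v)\cdot n)v',
\end{align}
and $\Lambda(v,v')$ is invertible. Moreover, $\cl P(Q_v)=\kappa(|v|)v$ with $\kappa$ positive and nondecreasing.
\end{lem}

\begin{proof}
The first assertions follow from \eqref{sol} and the bound $|\hat Q_v|\lesssim|\hat\vphi|/|k|$, which is locally uniform in $v$. Expanding the double cross product gives \eqref{force}. The eigenvalues of $\Lambda(v,v')$ are $1-v\cdot v'$ and $1-|v'|^2$. Finally, Plancherel's theorem gives
\[
\kappa(r)=\frac1{(2\pi)^3}\int\frac{\hat\vphi(k)^2}{|k|^2}\,\frac{1-\mu^2}{(1-r^2\mu^2)^2}\,dk,\qquad\mu=\frac{k_1}{|k|}.\qedhere
\]
\end{proof}

\section{The Radiation Field of Free Maxwell Waves}

In this section we describe the energy that a free wave sends to infinity in each direction. We use the translation representation of Lax and Phillips \cite{lp}. For $\om\in\s^2$, let $\Pi_\om$ be the orthogonal projection onto $\om^\perp$, and set
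\[
\chi(\sigma)=\int_{x_1=\sigma}\vphi\,dx_2dx_3,\qquad \beta(v,\om)=\frac{\Pi_\om v}{1-\om\cdot v}.
\]
Then $\chi$ is an even Schwartz function and $\hat\chi(\lambda)=\hat\vphi(\lambda\om)$. Let
\[
\cl Rf(\sigma,\om)=\p_\sigma\int_{\om\cdot x=\sigma}f\,dS,\qquad
\cl TF(u,\om)=\big(\Pi_\om\cl RE-\om\times\cl RB\big)(-u,\om).
\]
We regard all $L^2$ spaces as real Hilbert spaces.

\begin{ppn}\label{trans}
The map $\cl T$ extends to a bounded map $L^2(\R^3;\C^3)\to L^2(\R\times\s^2;\R^3)$. On divergence free fields, $\|\cl TF\|^2=8\pi^2\|F\|^2$. For all $F\in L^2$ and $|v|<1$,
\begin{gather}
\cl T\big[(S(t)F)(\cdot+x)\big](u,\om)=\cl TF(u+t-\om\cdot x,\om),\label{shift}\\
\cl T(v\vphi)(u,\om)=\chi'(-u)\Pi_\om v,\qquad \cl TQ_v(u,\om)=-\chi(u)\beta(v,\om).\label{TQ}
\end{gather}
\end{ppn}

\begin{proof}
The Fourier transform of $\cl Rf$ in $\sigma$ is $i\lambda\hat f(\lambda\om)$. Hence $\|\cl Rf\|^2=8\pi^2\|f\|^2$ and $\cl R\p_af=\om_a\p_\sigma\cl Rf$. If $F$ is divergence free, then $\cl RE$ and $\cl RB$ are orthogonal to $\om$. Under $(\sigma,\om)\mapsto(-\sigma,-\om)$, the function $\cl RE$ is odd and $\om\times\cl RB$ is even. This proves the norm identity.

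For a free wave, $\p_t\cl RE=\om\times\p_\sigma\cl RB$ and $\p_t\cl RB=-\om\times\p_\sigma\cl RE$. Thus $\p_t+\p_\sigma$ annihilates $\Pi_\om\cl RE-\om\times\cl RB$. Together with $\cl R[f(\cdot+x)](\sigma,\om)=\cl Rf(\sigma+\om\cdot x,\om)$, this gives \eqref{shift}. The first formula in \eqref{TQ} follows from $\cl R\vphi=\chi'$. The second follows from
\[
i\lambda\big(\Pi_\om\hat E_v-\om\times\hat B_v\big)(\lambda\om)=-\lambda^2(1+\om\cdot v)\hat\phi_v(\lambda\om)\Pi_\om v=-\hat\chi(\lambda)\beta(v,\om).\qedhere
\]
\end{proof}

In particular, for divergence free $F\in L^2$,
\begin{align}\label{weak}
(S(t)F)(\cdot+x)\rightharpoonup0\quad\text{as }t-|x|\to\infty.
\end{align}
The next lemma will separate the contributions of distant particles.

\begin{lem}\label{sphere}
Fix $\bar v<1$ and a Schwartz function $f$ on $\R$. Suppose that $T\in\R$, $X\in\R^3$ and $d\ge0$ satisfy $\big||X|-d\big|\le\bar v|T|$. Set $L=1+d$ and $w=(1+|T|/L)^{-3}$. Then for $h\in C^2(\s^2)$,
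\begin{align}
\Big|\int_{\s^2}h(\om)f(T-\om\cdot X)\,d\om\Big|&\lesssim\|h\|_{C^0}L^{-1}w,\label{sp1}\\
\Big|\int_{\s^2}h(\om)f'(T-\om\cdot X)\,d\om\Big|&\lesssim\|h\|_{C^2}\big(L^{-1}\la|T|-|X|\ra^{-2}+L^{-2}\big)w.\label{sp2}
\end{align}
\end{lem}

\begin{proof}
Let $\delta=\max(|T|-|X|,0)$. We claim that for every $n$ the two integrals are bounded, respectively, by constant multiples of
\begin{align}\label{sp3}
\|h\|_{C^0}\la X\ra^{-1}\la\delta\ra^{-n},\qquad
\|h\|_{C^2}\big(\la X\ra^{-1}\la|T|-|X|\ra^{-n}+\la X\ra^{-2}\la\delta\ra^{-n}\big).
\end{align}
This is clear if $|X|\le1$. Otherwise, let $\bar h(\mu)$ be the average of $h$ over the circle $\om\cdot X=\mu|X|$. The first integral is $2\pi\int_{-1}^1\bar h(\mu)f(T-\mu|X|)\,d\mu$, and the argument of $f$ has modulus at least $\delta$. This gives the first bound. The derivative of the circular average with respect to the polar angle vanishes at both poles, so $\|\bar h\|_{C^1([-1,1])}\lesssim\|h\|_{C^2}$. One integration by parts in $\mu$ gives the second bound.

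Since $|T|\le|X|+\delta$, the hypothesis implies $d\le2|X|+\delta$ and $(1-\bar v)|T|\le d+\delta$. Therefore $L\lesssim\la X\ra\la\delta\ra$ and $1+|T|/L\lesssim\la\delta\ra$. Inserting these in \eqref{sp3} with $n=6$ proves the lemma.
\end{proof}

\section{Reduction to the Decay of the Accelerations}

Fix a solution of \eqref{abr}. The goal of this section is the following.

\begin{ppn}\label{reduce}
If \eqref{acc} holds, then so does \eqref{res}.
\end{ppn}

We first construct $F_+$. This part does not use \eqref{acc}.

\subsection{Extraction of the Radiation}

As in \cite{iks1}, we subtract the instantaneous Coulomb fields. Set
\[
Z(t)=F(t)-\sum_je_jQ_{v_j(t)}(\cdot-q_j(t)),\qquad\Theta(t)=\cl TS(-t)Z(t).
\]
The field $Z(t)$ is divergence free and bounded in $L^2$. Define
\[
u_j(t,\om)=t-\om\cdot q_j(t),\qquad\beta_j(t,\om)=\beta(v_j(t),\om).
\]
Dots denote derivatives in $t$. We have
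\begin{align}\label{beta}
1-\bar v\le\dot u_j\le2,\qquad \beta_j\dot u_j=\Pi_\om v_j,\qquad\|\dot\beta_j(t)\|_{C^2(\s^2)}\lesssim|\dot v_j(t)|.
\end{align}

\begin{lem}\label{rad}
As $t\to\infty$, $S(-t)Z(t)$ converges weakly to a divergence free $F_+\in L^2$. Moreover,
\begin{align}\label{G}
\cl G(u,\om):=\sum_je_j\int_0^\infty\dot\beta_j(s,\om)\chi(u_j(s,\om)-u)\,ds=\cl TF_+-\Theta(0)\in L^2(\R\times\s^2).
\end{align}
\end{lem}

\begin{proof}
By \eqref{duh}, \eqref{shift} and \eqref{TQ},
\[
\p_t\,\cl TS(-t)F(t)=-\sum_je_j\chi'(u_j-u)\Pi_\om v_j,\qquad
\Theta(t)=\cl TS(-t)F(t)+\sum_je_j\chi(u_j-u)\beta_j.
\]
Using \eqref{beta}, we obtain
\begin{align}\label{theta}
\p_t\Theta=\sum_je_j\dot\beta_j(t,\om)\chi(u_j(t,\om)-u).
\end{align}
Since $u_j(s,\om)\ge(1-\bar v)s-|q_j(0)|$ for $s\geq 0$, the difference $\Theta(t)-\Theta(0)$ converges to $\cl G$ locally uniformly. It is bounded in $L^2$, so $\cl G\in L^2$ and the convergence is weak. The lemma follows because $\cl T$ is a multiple of an isometry on divergence free fields.
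\end{proof}

\subsection{Proof of Proposition \ref{reduce}}

Let $\Theta_+=\cl TF_+$. We must show that $\Theta(t)\to\Theta_+$ in norm. We pair the future and past Duhamel integrals, as in the double Duhamel argument of \cite{ckstt}:
\begin{align}\label{dd}
\|\Theta_+-\Theta(t)\|^2=\la\Theta_+-\Theta(t),\cl G\ra-\lim_{t'\to\infty}\la\Theta(t')-\Theta(t),\Theta(t)-\Theta(0)\ra.
\end{align}
The first term tends to zero as $t\to\infty$ by Lemma \ref{rad}. Let $f=\chi*\chi$. By \eqref{theta}, the last inner product is the sum over $k,l$ of
\[
e_ke_l\int_t^{t'}\int_{\s^2}\dot\beta_k(s',\om)\cdot\int_0^t\dot\beta_l(s,\om)f(T-\om\cdot X)\,ds\,d\om\,ds',
\]
where $T=s'-s$ and $X=q_k(s')-q_l(s)$. Integration by parts and \eqref{beta} show that the innermost integral equals
\[
\big[\beta_l(s,\om)f(T-\om\cdot X)\big]_{s=0}^{s=t}+\int_0^t\Pi_\om v_l(s)f'(T-\om\cdot X)\,ds .
\]

Since $s\le t\le s'$, Lemma \ref{sphere} applies with $d=|q_k(t)-q_l(t)|$. Put $a(t)=\sup_{s'\ge t}|\dot v_k(s')|$ and note that $w\le w_0(s'):=(1+(s'-t)/L)^{-3}$. By \eqref{sp1}, the boundary terms contribute at most
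\[
Ca(t)L^{-1}\int_t^\infty w_0\,ds'\lesssim a(t).
\]
For fixed $s'$, the function $s\mapsto T-|X|$ decreases at rate at least $1-\bar v$, so $\int_0^t\la T-|X|\ra^{-2}ds\lesssim1$. By \eqref{sp2}, the remaining term contributes at most
\[
Ca(t)\Big(L^{-1}\int_t^\infty w_0\,ds'+L^{-2}\int_0^\infty T(1+T/L)^{-3}dT\Big)\lesssim a(t).
\]
These bounds are independent of $t'$ and $d$. Thus \eqref{acc} implies that \eqref{dd} tends to zero. \qed

\section{Compactness}

In this section we show that a failure of \eqref{acc} produces an accelerating solution which emits no radiation. Given a smooth trajectory $q_j:\R\to\R^3$ with $|\dot q_j|\le\bar v<1$, let $\tau_j(\cdot,\om)$ be the inverse of $u_j(\cdot,\om)$. The \emph{world line} $\{(t,q_j(t))\}$ crosses the null plane $t-\om\cdot x=u$ at the time $\tau_j(u,\om)$. By \eqref{beta},
\begin{align}\label{db}
\p_u\Pi_\om q_j(\tau_j(u,\om))=\beta_j(\tau_j(u,\om),\om).
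\end{align}

\begin{defn}\label{nr}
A finite family of such trajectories, with charges $e_j$, is \emph{non-radiating} if for every $\om\in\s^2$ the function
$u\mapsto\sum_je_j\Pi_\om q_j(\tau_j(u,\om))$
is affine.
\end{defn}

\begin{ppn}\label{comp}
Assume \eqref{W}, and suppose that $\dot v_{j_0}(t)$ does not tend to zero as $t\to\infty$. Then there are a set $I\ni j_0$ of indices and a finite energy solution $(F^*,q^*,p^*)$ of \eqref{abr}, for the particles in $I$, which is non-radiating and has $\dot v^*_{j_0}(0)\ne0$. If \textup{(C)} holds, the distances $|q_j^*-q_k^*|$ are bounded on $\R$.
\end{ppn}

\begin{proof}
Choose $t_n\to\infty$ with $\inf_n|\dot v_{j_0}(t_n)|>0$. Set $x_n=q_{j_0}(t_n)$ and
\[
q_j^n(t)=q_j(t_n+t)-x_n,\qquad F^n(t)=F(t_n+t,\cdot+x_n).
\]
By Proposition \ref{cauchy}, we may pass to a subsequence such that $F^n(0)$ converges weakly, $q^n_j\to q_j^*$ in $C^\infty_{\rm loc}(\R)$ for $j$ in some set $I\ni j_0$, and $|q_j^n(0)|\to\infty$ for $j\notin I$.

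The densities of the particles outside $I$ tend weakly to zero. By \eqref{duh}, $F^n(t)$ converges weakly for every $t$ to a field $F^*(t)$ which solves Maxwell's equations with the sources in $I$. For $j\in I$, the functions $\vphi(\cdot-q_j^n(t))$ converge strongly in $L^2$, so the Lorentz force law passes to the limit. It remains to prove that the limit is non-radiating.

Let $\beta_j^n(s,\om)=\beta_j(t_n+s,\om)$. By \eqref{G},
\begin{align}\label{Gn}
\cl G(u+t_n-\om\cdot x_n,\om)=\sum_je_j\int_{-t_n}^\infty\dot\beta^n_j(s,\om)\chi(s-\om\cdot q_j^n(s)-u)\,ds .
\end{align}
The left side tends to zero in $L^2_{\rm loc}$, because $\cl G\in L^2$ and $t_n-|x_n|\to\infty$. The terms with $j\in I$ converge locally uniformly by dominated convergence.

Now let $j\notin I$. We test its term against $h_1(u)h_2(\om)$, with $h_1\in C_0^\infty(\R)$ and $h_2\in C^\infty(\s^2;\R^3)$. Write $f=\chi*h_1$ and $X(s)=q_j^n(s)$. After integrating by parts in $s$, the result is $-e_j$ times
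\[
\int_{\s^2}h_2\cdot\beta_j^n(-t_n,\om)f(-t_n-\om\cdot X(-t_n))\,d\om+\int_{-t_n}^\infty\int_{\s^2}h_2\cdot\Pi_\om\dot X(s)f'(s-\om\cdot X(s))\,d\om\,ds .
\]
Apply Lemma \ref{sphere} with $T=s$ and $d=|q_j^n(0)|$. Since $\int\la|s|-|X(s)|\ra^{-2}ds\lesssim1$ and $\int w\,ds\lesssim L$, this expression is $O(L^{-1})$, and it tends to zero.

Passing to the limit in \eqref{Gn} and changing variables from $s$ to $u_j^*(s,\om)$, we find for every $\om$ that
\[
\chi*g_\om=0,\qquad g_\om(u):=\p_u\sum_{j\in I}e_j\beta_j^*(\tau_j^*(u,\om),\om).
\]
The function $g_\om$ is bounded, and $\hat\chi$ is smooth and has no zeros by \eqref{W}. Taking Fourier transforms gives $g_\om=0$. In view of \eqref{db}, this completes the proof.
\end{proof}

\section{Rigidity Theorem}

We now show that the solution of Proposition \ref{comp} cannot exist.

\begin{ppn}\label{rig}
Let $(F,q,p)$ be a non-radiating finite energy solution of \eqref{abr}. Assume that \textup{(A)} holds, or that \textup{(B)} holds, or that all distances $|q_j-q_k|$ are bounded on $\R$. Then $\dot v_j\equiv0$ for every $j$.
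\end{ppn}

Definition \ref{nr} alone does not imply this conclusion. In the example \eqref{hyp}, a null plane meets the two world lines at the roots of an equation $x^2=1+b^2(u+\mu x)^2$ with $|\mu|\le1$. The sum of the roots is linear in $u$, so the motion is non-radiating.

We begin with two observations. The first disposes of charges that cancel each other.

\begin{lem}\label{neutral}
If a nonempty set of particles with total charge zero follows a single trajectory on an open time interval, then this trajectory has zero acceleration there.
\end{lem}

\begin{proof}
Let $v$ be the common velocity and $g=E^\vphi+v\times B^\vphi$ along the trajectory. Then $\frac d{dt}\big(v/\sqrt{1-|v|^2}\big)=(e_j/m_j)g$ for each particle $j$ in the set. Both signs of $e_j$ occur, so $g=0$.
\end{proof}

\begin{lem}\label{cone}
If $z=(t,x)\in\R^4$ is not on the world line of $q_k$, then the null line $z+\R(1,\om)$ meets that world line for at most two values of $\om\in\s^2$.
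\end{lem}

\begin{proof}
The function $s\mapsto|s-t|-|q_k(s)-x|$ is negative at $s=t$ and strictly monotone on each side of $t$.
\end{proof}

\subsection{Non-radiating Point Charges}

In this subsection we use only Definition \ref{nr}. Fix an orthonormal frame $(\e_1,\e_2,\om)$ of $\R^3$, of either orientation, and consider the linear forms
\[
U(t,x)=t-\om\cdot x,\qquad Y(t,x)=(\e_1+i\e_2)\cdot x .
\]
Two real points have the same values of $U$ and $Y$ exactly when they differ by a multiple of $(1,\om)$. Let $\zeta_j(u)\in\C$ be the value of $Y$ at the point of the $j$th world line where $U=u$. Define
\[
\nu_u=\sum_je_j\delta_{\zeta_j(u)},\qquad M_k(u)=\sum_je_j\zeta_j(u)^k,\quad k\ge0 .
\]
Since $(1-\bar v)|\tau_j(u,\om)|\le|u|+|q_j(0)|$, there is a constant $C_0$, independent of the frame, such that $|\zeta_j(u)|\le C_0$ for $|u|\le1$.

\subsubsection{Step 1: The multipole moments}

\begin{lem}\label{mom}
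Each $M_k$ is a polynomial of degree at most $k$.
\end{lem}

The proof adapts to null planes the classical argument of Darboux for the converse of Abel's theorem; see \cite{gri,hen}.

\begin{proof}
Let $V(t,x)=t+\om\cdot x$. For $\eta=\eta_1+i\eta_2\in\C$, set
\[
U_\eta=U+\bar\eta Y+\eta\bar Y+|\eta|^2V,\qquad Y_\eta=Y+\eta V .
\]
Then $U_\eta=(1+|\eta|^2)(t-\om_\eta\cdot x)$, where
\[
\om_\eta=\frac{(1-|\eta|^2)\om-2\eta_1\e_1-2\eta_2\e_2}{1+|\eta|^2}\in\s^2 .
\]
The form $Y_\eta$ vanishes on $(1,\om_\eta)$, so it is a linear combination of $U_\eta$ and the components of $\Pi_{\om_\eta}x$. Let $\zeta_j(u,\eta)$ be the value of $Y_\eta$ at the point of the $j$th world line where $U_\eta=u$, and let $M_k(u,\eta)=\sum_je_j\zeta_j(u,\eta)^k$. These functions are smooth, and Definition \ref{nr} gives $\p_u^2M_1=0$ for all $\eta$.

We have $\p_{\bar\eta}U_\eta=Y_\eta$ and $\p_{\bar\eta}Y_\eta=0$. If $\tau(u,\eta)$ is the crossing time, implicit differentiation yields $\p_{\bar\eta}\tau=-\zeta_j\p_u\tau$. Hence $\p_{\bar\eta}\zeta_j=-\zeta_j\p_u\zeta_j$, and
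\[
\p_{\bar\eta}M_k=-\frac k{k+1}\p_uM_{k+1},\qquad k\ge1 .
\]
By induction, $\p_u^{k+1}M_k=0$. Setting $\eta=0$ proves the lemma.
\end{proof}

\subsubsection{Step 2: An algebraic curve}

\begin{lem}\label{plane}
There is a polynomial $P(u,\zeta)$, monic in $\zeta$, with the following properties.
\begin{itemize}
\item[(a)] If $u,\zeta\in\C$ and $P(u,\zeta)=0$, then $|\zeta|\le C_0(1+2|u|)$.
\item[(b)] For all but finitely many real $u$, the roots of $P(u,\cdot)$ are simple and are exactly the atoms of $\nu_u$.
\item[(c)] To each irreducible factor of $P$ there corresponds a constant $c\ne0$ such that, for all but finitely many real $u$, the measure $\nu_u$ has mass $c$ at every root of that factor.
\end{itemize}
\end{lem}

\begin{proof}
Let $r$ be the largest number of atoms of $\nu_u$ for $u\in\R$. If $r=0$, take $P=1$. Otherwise, we use Kronecker's Hankel determinant
\[
H(u)=\det\big(M_{a+b}(u)\big)_{0\le a,b<r}.
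\]
If $\nu_u$ has $r$ atoms $\xi_i$ with masses $c_i$, then $H(u)=\prod_ic_i\prod_{i<l}(\xi_i-\xi_l)^2\ne0$. If it has fewer atoms, then $H(u)=0$. By Lemma \ref{mom}, $H$ is a nonzero polynomial, so $\nu_u$ has exactly $r$ atoms for all but finitely many real $u$.

For such $u$, let $P(u,\zeta)=\sum_{b\le r}P_b(u)\zeta^b$ be the monic polynomial with these roots. Then
\begin{align}\label{rec}
\sum_{b=0}^rP_b(u)M_{a+b}(u)=0,\qquad a\ge0 .
\end{align}
The first $r$ equations show that each $P_b$ is a rational function with denominator $H$. Thus \eqref{rec} holds for every complex $u$ with $H(u)\ne0$. For such $u$ it follows that
\[
\sum_{k\ge0}M_k(u)\zeta^{-k-1}=\frac{R(u,\zeta)}{P(u,\zeta)},
\]
where $R$ is a polynomial in $\zeta$ of degree less than $r$, with coefficients rational in $u$. Since $H(u)\ne0$, the sequence $M_k(u)$ satisfies no recurrence of order less than $r$. Hence $R(u,\cdot)$ and $P(u,\cdot)$ have no common root.

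By Bernstein's inequality, a polynomial of degree at most $k$ which is bounded by $1$ on $[-1,1]$ is bounded by $(1+2|u|)^k$ at $u\in\C$. Therefore
\[
|M_k(u)|\le C_0^k(1+2|u|)^k\sum_j|e_j|,
\]
and the series converges for $|\zeta|>C_0(1+2|u|)$. This proves (a) when $H(u)\ne0$. In particular the $P_b$ are locally bounded, so they are polynomials, and (a) holds for all $u$ by continuity. Property (b) holds by construction.

For real $u$ with $H(u)\neq 0$, the mass of $\nu_u$ at a root is the residue $R/\p_\zeta P$. On the zero set of an irreducible factor of $P$, this is a rational function. At infinitely many points it takes values in the finite set of nonzero partial sums of the $e_j$. It is therefore constant, which proves (c).
\end{proof}

We normalize the irreducible factors of $P$ to be monic in $\zeta$. By (a), a factor of degree one in $\zeta$ has the form $\zeta-\alpha-\alpha'u$ with $\alpha,\alpha'\in\C$.

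\subsection{Proof of Proposition \ref{rig} under (B) or for Bounded Distances}

We first show that, for every frame, each irreducible factor $P'$ of $P$ has degree one in $\zeta$. If the degree were larger, Lemma \ref{plane} would give two distinct atoms of some $\nu_u$ with the same nonzero mass. This is impossible under (B).

Suppose instead that $|q_j-q_k|\le d$ on $\R$ for all $j,k$. Then $|\tau_j-\tau_k|\le d/(1-\bar v)$, so the differences $\zeta_j-\zeta_k$ are bounded on $\R$. The mean $\ell(u)$ of the roots of $P'(u,\cdot)$ is a polynomial. The coefficients of $\xi\mapsto P'(u,\ell(u)+\xi)$ are polynomials in $u$ which are bounded on $\R$, so they are constant. Thus $P'$ splits into factors of degree one, and by irreducibility it has degree one.

Now suppose that $\dot v_j\ne0$ on an open interval. After shrinking the interval, we may assume that each $q_k$ either equals $q_j$ throughout it or differs from $q_j$ throughout it. By Lemma \ref{neutral}, the particles of the first kind have nonzero total charge. Fix $t_0$ in the interval and put $u_0=u_j(t_0,\om)$.

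By Lemma \ref{cone}, for all but finitely many $\om$ we have $\zeta_k(u_0)\ne\zeta_j(u_0)$ for every particle $k$ of the second kind. Then $\zeta_j(u)$ is an atom of $\nu_u$ for $u$ near $u_0$. By Lemma \ref{plane}, the graph of $\zeta_j$ near $u_0$ lies in a finite union of lines. Since $\zeta_j$ is smooth, $\zeta_j''(u_0)=0$. By \eqref{db}, this says that $\dot\beta_j(t_0,\om)=0$, and by continuity the same holds for all $\om$. For $\om\perp\dot v_j(t_0)$ we have $\dot\beta_j=\dot v_j/(1-\om\cdot v_j)$. Hence $\dot v_j(t_0)=0$, a contradiction. \qed

\subsection{Proof of Proposition \ref{rig} under (A)}

The proof has four steps. We show that the world lines are analytic, that they form the real part of an algebraic curve in $\C^4$, and that the field acting on them is entire. The conclusion then follows from Liouville's theorem.

\subsubsection{Step 1: Analyticity of the trajectories}

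The symbol of $S(t)$ is the matrix $e^{tk\times}$, whose norm is at most $e^{|t||k|}$ for $t\in\C$. Fix $t_0\in\R$. By (A), the functions
\[
\Phi(t,x)=\int e^{ik\cdot x}e^{(t-t_0)k\times}\hat\vphi(k)\hat F(t_0,k)\frac{dk}{(2\pi)^3},\qquad
\cl K(t,x)=\int e^{ik\cdot x}e^{tk\times}\hat\vphi(k)^2\frac{dk}{(2\pi)^3}
\]
are entire on $\C^4$. By \eqref{duh},
\begin{align}\label{volt}
F^\vphi(t,x)=\Phi(t,x)-\int_{t_0}^t\sum_je_j\cl K(t-s,x-q_j(s))\dot q_j(s)\,ds .
\end{align}
If $g$ is entire, then the real and imaginary parts of $g|_{\R^4}$ also extend to entire functions, since $\overline{g(\bar z)}$ is entire.

Substituting \eqref{volt} in \eqref{abr}, we see that $y=(q,p)$ solves an equation
\[
\dot y(t)=a(t,y(t))+\int_{t_0}^tb(t,s,y(t),y(s))\,ds,
\]
with $a$ and $b$ holomorphic near the initial point. The Picard iteration converges on a small complex disc centered at $t_0$, and solutions on a real interval are unique. Thus every $q_j$ is real analytic.

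Two trajectories are therefore either identical or equal only at a discrete set of times. We assign to each distinct world line the total charge of the particles on it. Lemma \ref{neutral} handles the world lines of charge zero, and they contribute neither to $\nu_u$ nor to \eqref{volt}. For each $c\ne0$, let $I_c$ contain one index for each world line of charge $c$.

\subsubsection{Step 2: The complexified world lines}

\begin{lem}\label{space}
If $I_c\ne\varnothing$, there is an algebraic set $\Gamma_c\subset\C\times\C^3$ such that
\begin{itemize}
\item[(a)] $|y|\lesssim1+|t|$ for all $(t,y)\in\Gamma_c$;
\item[(b)] for real $t$, the fiber $\{y\in\C^3:(t,y)\in\Gamma_c\}$ is exactly $\{q_j(t):j\in I_c\}$.
\end{itemize}
\end{lem}

\begin{proof}
For each frame, put
\[
P_c(u,\zeta)=\prod_{j\in I_c}(\zeta-\zeta_j(u)),\qquad u\in\R .
\]
By Lemma \ref{cone}, for all but finitely many $\om$ the analytic functions $\zeta_j$ belonging to distinct world lines are distinct. For these $\om$, Lemma \ref{plane} shows that $P_c$ is the product of the irreducible factors of $P$ with mass $c$. Hence $P_c$ is a polynomial of total degree $|I_c|$, and its complex zeros satisfy $|\zeta|\le C_0(1+2|u|)$. Both properties extend to every frame by continuity.

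Extend $U$ and $Y$ to complex linear forms on $\C^4$, and define
\[
\Gamma_c=\{z\in\C^4:P_c(U(z),Y(z))=0\text{ for every orthonormal frame}\}.
\]
This is an algebraic set containing the world lines indexed by $I_c$.

Let $z=(t,y)\in\Gamma_c$, and write $y=a+ib$ with $a,b\in\R^3$. Choose $\om$ orthogonal to both $a$ and $b$, so that $U(z)=t$. The frames $(\e_1,\pm\e_2,\om)$ give $|\e_1\cdot y\pm i\e_2\cdot y|\le C_0(1+2|t|)$. Since $\om\cdot y=0$, this proves (a).

To prove (b), let $t$ be real. If $b=0$, then for every $\om$ there is $j\in I_c$ with $Y(z)=\zeta_j(U(z))$. Thus every null line through $z$ meets one of the world lines indexed by $I_c$. By Lemma \ref{cone}, $z$ lies on one of them.

Suppose that $b\ne0$. For any unit vector $\om\perp b$, take $\e_2=b/|b|$ and $\e_1=\e_2\times\om$. Then $U(z)$ is real, and $z$ has the same values of $U$ and $Y$ as the real point $(t,a-|b|\e_1)$. Consequently, one of the world lines passes through a point
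\[
\big(t+\lambda,\ a-|b|\,\e_2\times\om+\lambda\om\big),\qquad\lambda\in\R .
\]
Different $\om$ give different points. All these points $(s,x)$ satisfy $|x-a|^2-(s-t)^2=|b|^2$. Hence, for some $j$, the analytic function
\[
s\mapsto|q_j(s)-a|^2-(s-t)^2-|b|^2
\]
has infinitely many real zeros. This is impossible, because it tends to $-\infty$ as $|s|\to\infty$.
\end{proof}

By (a), the fibers of $\Gamma_c$ over the $t$-plane are bounded algebraic sets, so they are finite. Thus $\Gamma_c$ consists of an algebraic curve and possibly finitely many points, and its projection to the $t$-plane is proper. Outside a finite set $\Sigma\subset\C$, it is locally a disjoint union of graphs of holomorphic functions $y_i(t)$. By (b) and analyticity, over any real interval disjoint from $\Sigma$ these functions are the $q_j$, $j\in I_c$.

\subsubsection{Step 3: The field is entire}

\begin{lem}\label{entire}
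The functions $E^\vphi$ and $B^\vphi$ extend to entire functions on $\C^4$.
\end{lem}

\begin{proof}
Fix $c$ and consider the sum over the sheets of $\Gamma_c$,
\[
g_c(s,t,x)=\sum_i\cl K(t-s,x-y_i(s))\,y_i'(s).
\]
It is single valued and holomorphic on $(\C\setminus\Sigma)\times\C^4$. Near $s_0\in\Sigma$, the $y_i$ are bounded algebraic functions. Their Puiseux expansions give $y_i'(s)=O(|s-s_0|^{\delta-1})$ for some $\delta>0$. The singularity of $g_c$ at $s_0$ is therefore removable, and $g_c$ is entire on $\C^5$. For real $s$, the integrand in \eqref{volt} is $\sum_cc\,g_c(s,t,x)$. Hence $F^\vphi$ extends to an entire function, and so do its real and imaginary parts.
\end{proof}

\subsubsection{Step 4: Conclusion of the proof}

Let $j$ be a particle on a world line of charge $c\ne0$. Some arc of this world line lies in the smooth part of an irreducible curve contained in $\Gamma_c$. Let $X$ be the normalization of that curve. It is obtained from a compact connected Riemann surface $\overline X$ by removing finitely many points, and the coordinates $(t,y)$ are meromorphic on $\overline X$ and holomorphic on $X$. For $a=1,2,3$, set
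\[
h_a=\frac{m_j^2\,(dy^a)^2}{dt^2-dy\cdot dy}.
\]
The denominator does not vanish on the arc. Thus $h_a$ is a meromorphic function on $\overline X$, and it equals $(p_j^a)^2$ on the arc.

Along the arc, the Lorentz force law reads
\[
dp_j=e_j\big(E^\vphi(t,y)\,dt+dy\times B^\vphi(t,y)\big).
\]
By Lemma \ref{entire}, the right side is a holomorphic one-form on $X$. Hence $p_j^a$ continues to a holomorphic function on the universal cover of $X$. Its square is $h_a$ by the identity theorem, so $h_a$ has no poles on $X$.

At each point of $\overline X\setminus X$, the function $t$ has a pole, by Lemma \ref{space}(a). Such a point is therefore the endpoint of a path along which $t$ is real and tends to $+\infty$. Eventually this path is one of the real world lines, so $|dy/dt|\le\bar v$ and $h_a$ is bounded on it. Thus $h_a$ has no poles on $\overline X$, and it is constant. It follows that $p_j$ is constant on the arc, and by analyticity on all of $\R$. This completes the proof of Proposition \ref{rig}. \qed

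\subsection{Proofs of Theorem \ref{t1}, Theorem \ref{t2} and Corollary \ref{c1}}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
If \eqref{acc} fails, Proposition \ref{comp} gives a non-radiating solution with nonzero acceleration. Conditions (A) and (B) are inherited by any subset of the particles, and under (C) the distances in the limit solution are bounded. In each case we contradict Proposition \ref{rig}. Thus \eqref{acc} holds, and \eqref{res} follows from Proposition \ref{reduce}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
In all three cases \eqref{acc} and \eqref{res} hold. By \eqref{weak} and Lemma \ref{sollem}, the free wave in \eqref{res} is asymptotically orthogonal to translates of $L^2$-compact families centered at the particles. The force law and \eqref{force} therefore give
\begin{align}\label{bal}
\sum_ke_k\Lambda(v_j,v_k)\nabla W_{v_k}(q_j-q_k)\to0\qquad\text{for every }j.
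\end{align}
Since $\cl P(S(t)F_+)$ is constant, conservation of momentum shows in the same way that
\begin{align}\label{momc}
\sum_jp_j+\cl P\Big(\sum_je_jQ_{v_j}(\cdot-q_j)\Big)\quad\text{converges as }t\to\infty.
\end{align}

Suppose that $q_j-q_1\to0$ and $v_j-v_1\to0$ for all $j$. Let $m$ and $e$ be the total mass and charge. By \eqref{momc}, the vector
\[
\big(m(1-|v_1|^2)^{-1/2}+e^2\kappa(|v_1|)\big)v_1
\]
converges. It is a continuous injective function of $v_1$ on $\{|v_1|\le\bar v\}$, so $v_1$ converges. This proves (i).

Under (C), each $q_j-q_1$ is bounded and its second derivative tends to zero, so its first derivative tends to zero. Since $\Lambda(v,v)$ is $1-|v|^2$ times the identity, \eqref{bal} proves (ii).

For (iii), let $\hat\vphi$ be a multiple of $e^{-a|k|^2}$. Then $\hat W_v$ is a positive multiple of
\[
\int_0^\infty e^{-2a|k|^2-s(|k|^2-(v\cdot k)^2)}\,ds .
\]
Thus $W_v$ is a positive superposition of centered Gaussians, and $\nabla W_v(x)=0$ only at $x=0$. By \eqref{bal}, $\nabla W_{v_2}(q_1-q_2)\to0$. The only possible limit points of $|q_1-q_2|$ in $[0,\infty]$ are therefore $0$ and $\infty$, and by continuity exactly one of them occurs. If $q_1-q_2\to0$, then $v_1-v_2\to0$ by (ii), and the velocities converge by the argument for (i).

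Finally, the orthogonal projection of $F$ onto gradient fields is $\sum_je_jQ_0(\cdot-q_j)$. If $|q_1-q_2|\to\infty$, it follows that $\cl E\ge m_1+m_2+\frac12(e_1^2+e_2^2)\|Q_0\|_{L^2}^2$. This proves the last assertion.
\end{proof}

\end{document}
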